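\documentclass[reqno,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\VV}{\mathcal V}
\newcommand{\MMM}{\mathfrak M}
\newcommand{\bw}{\mathbf w}
\newcommand{\bF}{\mathbf F}
\newcommand{\bS}{\mathbf S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}

\title[The spectrum of the large sieve for Dirichlet characters]{Limiting spectrum and optimal constant of the large sieve for Dirichlet characters}
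\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The large sieve for primitive Dirichlet characters of conductor at most $Q$ says that a certain $N\times N$ Gram matrix has no eigenvalue above $N+Q^2-1$. We describe the spectrum of this matrix when $N\sim\alpha Q^2$. The eigenvalues, divided by $Q^2$, have a non-degenerate limiting distribution. The right endpoint of its support is exactly the best constant in the inequality, taken over all $N$ and $Q$ with $N-1<\alpha Q^2$, large or small. We deduce that the bound $N+Q^2$ can be attained asymptotically if and only if $\alpha$ is an integer, and we show that characters of prime conductor already attain it. The main step is to reproduce an extremal sequence from any one instance of the inequality in a positive proportion of the spectrum of all much larger instances.
\end{abstract}

\maketitle

\section{Introduction}

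Let $N$ and $Q$ be positive integers. For all complex numbers $a_n$, the multiplicative large sieve gives
\begin{equation}\label{mls}
\sum_{q\leqslant Q}\frac{q}{\varphi(q)}\ \sideset{}{^*}\sum_{\chi\bmod q}\Big|\sum_{n\leqslant N}a_n\chi(n)\Big|^2\leqslant (N+Q^2-1)\sum_{n\leqslant N}|a_n|^2 ,
\end{equation}
where the star restricts the sum to primitive characters, the character modulo $1$ included. This formulation goes back to Gallagher \cite{Ga} and to Bombieri and Davenport \cite{BD1}. It is deduced by means of Gauss sums from the additive inequality
\begin{equation}\label{als}
\sum_{\theta\in\FF_Q}\Big|\sum_{n\leqslant N}a_ne(n\theta)\Big|^2\leqslant (N+Q^2-1)\sum_{n\leqslant N}|a_n|^2 ,
\end{equation}
in which $e(x)=e^{2\pi ix}$ and $\FF_Q\subset\Q/\Z$ consists of the fractions with denominator at most $Q$. The constant $N+Q^2$ is due to Montgomery and Vaughan \cite{MV}, and the one displayed to Selberg; see \cite{Mo}.

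Write the left-hand side of \eqref{mls} as $\langle Ga,a\rangle$, where $G$ is a positive semidefinite $N\times N$ matrix, and let $\lambda_1\geqslant\dots\geqslant\lambda_N$ be the eigenvalues of $G$. Then $\lambda_1=\lambda_1(Q,N)$ is the best constant in \eqref{mls}, while the typical size of the form is recorded by the measure
$$
\mu_{Q,N}=\frac1N\sum_{i\leqslant N}\delta_{\lambda_i/Q^2}.
$$
We are interested in both objects when $N\asymp Q^2$. Here it is not obvious that \eqref{mls} should ever be close to an equality, since its proof is wasteful in two places. The passage to \eqref{als} adds the imprimitive characters, which make up a positive proportion of all characters. The proof of \eqref{als} then uses only the minimal spacing of $\FF_Q$, and the classical cases of equality for such a bound \cite{BD2} involve $Q^2$ equally spaced points. There are only about $\frac{18}{\pi^4}Q^2\approx0.185\,Q^2$ characters in \eqref{mls}.

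For the additive form \eqref{als}, Ramar\'e \cite{Ra} computed the second moment of the eigenvalues and conjectured that they have a limiting distribution. Boca and Radziwi\l\l\ \cite{BR} proved his conjecture. Their theorem does not cover \eqref{mls}, and in general a limiting distribution gives no upper bound for the largest eigenvalue. For characters, Conrey, Iwaniec and Soundararajan \cite{CIS} obtained asymptotic formulas for special sequences $a_n$. Recent work on sparser families, such as \cite{BCLZ} on polynomial moduli and \cite{dF} on characters of fixed order, concerns the rate of growth of the norm. We know of no earlier result giving the limit of $\mu_{Q,N}$ or of $\lambda_1/Q^2$.

For $\alpha>0$ put
\begin{equation}\label{defC}
C(\alpha)=\sup\Big\{\frac{\lambda_1(Q,N)}{Q^2}:\ Q,N\geqslant1,\ N-1<\alpha Q^2\Big\}.
\end{equation}
No limit is taken in this definition. Our main result is that this constant can be read off from the limiting spectrum.

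\begin{cor}\label{Cmain}
For every $\alpha>0$ there is a probability measure $\mu_\alpha$, not a point mass, such that $\mu_{Q,N}\to\mu_\alpha$ weakly whenever $Q\to\infty$ and $N\sim\alpha Q^2$. Its mean is $18/\pi^4$, and
$$
\max\supp\mu_\alpha=C(\alpha).
$$
If in addition $N\leqslant\alpha Q^2$, or if $\alpha$ is not one of the countably many discontinuities of the non-decreasing function $C$, then
$$
\lambda_1(Q,N)\sim C(\alpha)Q^2 .
$$
\end{cor}

\begin{cor}\label{Csharp}
Let $\alpha\geqslant0$. There is a sequence of pairs $(Q,N)$ with $Q\to\infty$, $N/Q^2\to\alpha$ and $\lambda_1(Q,N)\sim N+Q^2$ if and only if $\alpha$ is an integer.
\end{cor}

\begin{remark}
We will see that $C(\alpha)\geqslant1$. Thus, however small $\alpha$ is, a positive proportion of the eigenvalues exceed $(1-\varepsilon)Q^2$, which for small $\varepsilon$ is more than five times their mean.
\end{remark}

The measure $\mu_\alpha$ is obtained from the moments
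$$
\MMM_\ell(Q)=\int t^\ell\,d\mu_{Q,N}(t)=\frac{\Tr G^\ell}{NQ^{2\ell}} .
$$
Some notation is needed to describe their limits. For an integer $z\geqslant2$, let $W$ be the product of the primes up to $z$. Fix a smooth function $f:\R\to[0,1]$, compactly supported in $(0,\alpha)$ and equal to $1$ on $[1/z,\alpha-1/z]$, and write $\widehat f(t)=\int f(u)e(-tu)\,du$. For real $x$, $y>0$ and $\bw=(m,k)\in\Z^2$, set
$$
v(\bw)=mx+ky,\qquad t(\bw)=\frac{m}{y\,v(\bw)},
$$
and let $\VV(x,y)$ be the set of coprime pairs $\bw$ with $0<v(\bw)\leqslant1$. Primitivity at the primes dividing $W$ is encoded by explicit $W\times W$ projection matrices $K(\cdot,\cdot)$, defined in \eqref{defK}. With the convention $\bw_1=\bw_{\ell+1}=(0,1)$, put
$$
\kappa(\bw_1,\dots,\bw_\ell)=\frac1{|\SL_2(\Z/W\Z)|}\sum_{\gamma\in\SL_2(\Z/W\Z)}\Tr\prod_{i=1}^{\ell}K\big(\bw_i\gamma,v(\bw_i)\big)
$$
and
\begin{equation}\label{Mz}
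M_{\ell,z}(\alpha)=\frac{6}{\pi^2\alpha}\iint\limits_{0<x<y<1}\ \sum_{\bw_2,\dots,\bw_\ell\in\VV(x,y)}\kappa(\bw_1,\dots,\bw_\ell)\prod_{i=1}^{\ell}\widehat f\Big(\frac{t(\bw_{i+1})-t(\bw_i)}{W}\Big)\,dx\,dy .
\end{equation}

\begin{theorem}\label{Tmom}
Let $\ell\geqslant1$ and $\alpha>0$.

{\rm (i)} If $Q\to\infty$ and $N\sim\alpha Q^2$, then $\MMM_\ell(Q)$ tends to a limit $M_\ell(\alpha)$. The expression \eqref{Mz} converges absolutely, and for every $z\geqslant2$ we have
$$
M_\ell(\alpha)=M_{\ell,z}(\alpha)+O_{\ell,\alpha}(1/z).
$$

{\rm (ii)} The function $M_\ell$ is locally Lipschitz on $(0,\infty)$.
\end{theorem}

The next theorem rules out outlying eigenvalues. It says that the largest eigenvalue of any one instance of \eqref{mls} reappears in the bulk of the spectrum.

\begin{theorem}\label{Tedge}
{\rm (i)} Suppose that $N_0-1<\alpha Q_0^2$, and let $\lambda<\lambda_1(Q_0,N_0)/Q_0^2$. There is $\eta>0$ such that, if $Q\to\infty$ and $N\sim\alpha Q^2$, then eventually at least $\eta N$ eigenvalues of $G$ exceed $\lambda Q^2$.

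{\rm (ii)} For an absolute constant $c_0>0$ and all $\alpha>0$,
$$
\lceil\alpha\rceil\leqslant C(\alpha)\leqslant\alpha+1-c_0\frac{\sin^2\pi\alpha}{(1+\alpha)^2}.
$$
\end{theorem}

The lower bound requires neither composite moduli nor the weight $q/\varphi(q)$.

\begin{theorem}\label{Tprime}
If $\alpha>0$, $Q\to\infty$ and $N\sim\alpha Q^2$, then there are non-zero sequences $(a_n)$ with
$$
\sum_{\substack{p\leqslant Q\\ p\ \mathrm{prime}}}\ \sideset{}{^*}\sum_{\chi\bmod p}\Big|\sum_{n\leqslant N}a_n\chi(n)\Big|^2\geqslant\big(\lceil\alpha\rceil-o(1)\big)Q^2\sum_{n\leqslant N}|a_n|^2 .
$$
\end{theorem}

\begin{proof}[Deduction of Corollaries \ref{Cmain} and \ref{Csharp}]
By \eqref{mls}, the measures $\mu_{Q,N}$ are eventually supported in $[0,\alpha+2]$. Theorem \ref{Tmom} and the Weierstrass approximation theorem show that they converge to a measure $\mu_\alpha$ depending only on $\alpha$. Let $\varphi^*=\varphi*\mu$ count primitive characters. Then
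$$
\Tr G=\sum_{q\leqslant Q}\frac{q\varphi^*(q)}{\varphi(q)}\sum_{\substack{n\leqslant N\\(n,q)=1}}1=N\sum_{q\leqslant Q}\varphi^*(q)+O(Q^3)\sim\frac{18}{\pi^4}NQ^2 ,
$$
which gives the mean.

The choice $N=\lfloor\alpha Q^2\rfloor$ shows that $\supp\mu_\alpha\subseteq[0,C(\alpha)]$. By Theorem \ref{Tedge}(i), $\mu_\alpha([\lambda,\infty))>0$ for every $\lambda<C(\alpha)$. Hence $\max\supp\mu_\alpha=C(\alpha)$. Since $C(\alpha)\geqslant1>18/\pi^4$, the measure is not a point mass. Theorem \ref{Tedge}(i) and \eqref{defC} also give
\begin{equation}\label{sandwich}
C(\alpha)\leqslant\liminf\frac{\lambda_1}{Q^2}\leqslant\limsup\frac{\lambda_1}{Q^2}\leqslant\lim_{\beta\downarrow\alpha}C(\beta),
\end{equation}
and the last term may be replaced by $C(\alpha)$ if $N\leqslant\alpha Q^2$. This proves Corollary \ref{Cmain}.

If $\alpha\notin\Z$, the last term of \eqref{sandwich} is smaller than $\alpha+1$ by Theorem \ref{Tedge}(ii). If $\alpha\in\Z$ and $N=\lfloor(\alpha+\varepsilon)Q^2\rfloor$ with $\varepsilon>0$ fixed, then $\lambda_1\geqslant(\alpha+1-o(1))Q^2$. Letting $\varepsilon$ tend to zero slowly with $Q$ proves Corollary \ref{Csharp}.
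\end{proof}

We have no closed formula for $C(\alpha)$, apart from its right-hand limits at the integers. We also do not know whether $\mu_\alpha$ has a density away from the origin.

\subsection{Outline of the proofs}
In Section \ref{proj} we express \eqref{mls} through commuting projections on $\ell^2(\FF_Q)$, one for each prime $p$. They link fractions that differ by a multiple of $1/p$, so the problem is not local on the circle. The primes $p>z$ have a small effect on traces, and the remaining projections become local after multiplication by $W$. What results is an additive large sieve with matrix weights.

Sections \ref{smooth} and \ref{moments} evaluate its moments. We use two devices from the scalar case. The first, due to Boca and Radziwi\l\l\ \cite{BR}, is to control the cost of smoothing by the large sieve itself. The second is the divisor switching of Boca and Zaharescu \cite{BZ}, also used in \cite{BR}, which parametrizes the fractions near a given one.

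Section \ref{edge} treats the largest eigenvalue. We localize a top eigenvector for $(Q_0,N_0)$ and copy it to $\gg Q^2$ places in $\FF_Q$, using matrices congruent to the identity modulo $W$. On average the primes $p>z$ barely affect the copies, and \eqref{als} prevents the copies from concentrating in a subspace of small dimension. The upper bound in Theorem \ref{Tedge}(ii) is proved in the appendix.

\section{Primitive characters and Farey fractions}\label{proj}

\subsection{The projections $R_p$}
Let $\Phi:\C^N\to\ell^2(\FF_Q)$ send $a$ to the restriction of $S(\theta)=\sum_{n\leqslant N}a_ne(n\theta)$. By \eqref{als}, $\|\Phi\|^2\leqslant N+Q^2$.

Write $q(\theta)$ for the denominator of $\theta$. For a prime $p$ and $U\in\ell^2(\FF_Q)$, put $(R_pU)(\theta)=0$ if $p\nmid q(\theta)$. If $p\mid q(\theta)$, let $(R_pU)(\theta)$ be the mean of $U$ over the set
$$
\{\theta'\in\theta+p^{-1}\Z/\Z:\ q(\theta')=q(\theta)\}.
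$$

\begin{lemma}
The $R_p$ are commuting orthogonal projections. With $P=\prod_p(1-R_p)$, we have $G=\Phi^*P\Phi$.
\end{lemma}

\begin{proof}
Identify the fractions $b/q$ of denominator $q$ with $(\Z/q\Z)^\times$. If $p\mid q$, then $R_p$ averages over the cosets of the kernel of reduction modulo $q/p$. It is therefore the orthogonal projection onto the span of the characters induced from modulus $q/p$. Hence the $R_p$ commute, and $P$ projects onto the span of the primitive characters. Thus
$$
\|PS\|^2=\sum_{q\leqslant Q}\frac1{\varphi(q)}\ \sideset{}{^*}\sum_{\chi\bmod q}\Big|\sum_{b\bmod q}\overline\chi(b)S(b/q)\Big|^2 .
$$
The innermost sum is $\sum_na_n\chi(n)$ times a Gauss sum of modulus $\sqrt q$.
\end{proof}

For an integer $z\geqslant1$ and $W=\prod_{p\leqslant z}p$, factor
$$
P=P_WP',\qquad P_W=\prod_{p\leqslant z}(1-R_p),\qquad P'=\prod_{p>z}(1-R_p).
$$
We have $0\leqslant P_W-P\leqslant\sum_{p>z}R_p$ and $\Tr R_p=\sum_{d\leqslant Q/p}\varphi(d)\leqslant Q^2/p^2$. Therefore
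\begin{equation}\label{trP}
\Tr(P_W-P)\leqslant Q^2/z .
\end{equation}

\subsection{Block decomposition of $P_W$}
Let $\xi=c/s$ be a rational number in lowest terms, with $s\geqslant1$. The \emph{fibre} over $\xi$ consists of the $W$ points $\theta_h=(\xi+h)/W\in\Q/\Z$, indexed by $h\in\Z/W\Z$. Since $(c+hs,s)=1$,
\begin{equation}\label{den}
q(\theta_h)=s\,r(h),\qquad\text{where}\qquad r(h)=\frac{W}{(c+hs,W)}.
\end{equation}
So $\FF_Q$ is covered by the fibres with $s\leqslant Q$. A prime dividing both $W$ and $s$ divides $r(h)$. Hence a prime $p\mid W$ divides $q(\theta_h)$ exactly when it divides $r(h)$.

For $p\mid W$, the operator $R_p$ acts on each fibre by the following matrix $\widetilde R_p$. A coordinate $h$ with $p\nmid r(h)$ is replaced by $0$. Any other coordinate is replaced by the mean of the coordinates $h'\equiv h\pmod{W/p}$ with $r(h')=r(h)$. For $v>0$ define
\begin{equation}\label{defK}
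K\big((c,s),v\big)=\operatorname{diag}\big(\mathbf 1_{v\,r(h)\leqslant1}\big)\prod_{p\mid W}(1-\widetilde R_p).
\end{equation}
The factors are commuting orthogonal projections, and we read off three properties.
\begin{itemize}
\item[(K1)] $K((c,s),v)$ is an orthogonal projection depending on $(c,s)$ only modulo $W$.
\item[(K2)] It is non-increasing in $v$, and it vanishes for $v>1$.
\item[(K3)] Replacing $c$ by $c+js$ conjugates it by the cyclic shift of the coordinates by $j$.
\end{itemize}
If functions on $\FF_Q$ are extended by zero to whole fibres, then $P_W$ is block diagonal, with block $K((c,s),s/Q)$ over $c/s$. In particular, writing $\bS(\xi)=\big(S((\xi+h)/W)\big)_{h\bmod W}$ for real $\xi$, we have
\begin{equation}\label{blocks}
\|P_WS\|^2=\sum_{0\leqslant c/s<1}\big\|K((c,s),s/Q)\,\bS(c/s)\big\|^2 .
\end{equation}
The summand is unchanged when an integer is added to $c/s$.

\subsection{Counting coprime pairs}
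We will use the following standard count.

\begin{lemma}\label{count}
Let $\Omega\subset\R^2$ be bounded and Jordan measurable, let $L\geqslant1$, and suppose that $(u',u,L)=1$. As $Q\to\infty$, the number of coprime pairs $(s',s)\in Q\Omega$ with $(s',s)\equiv(u',u)\pmod L$ is
$$
\Big(\frac6{\pi^2}\operatorname{area}(\Omega)+o(1)\Big)\frac{Q^2}{J(L)},
$$
where $J(L)=L^2\prod_{p\mid L}(1-p^{-2})$ is the number of such classes $(u',u)$.
\end{lemma}

\begin{proof}
Detect coprimality by summing $\mu(d)$ over the common divisors $d$, which are prime to $L$. A fixed $d$ contributes $(\mu(d)\operatorname{area}(\Omega)+o(1))Q^2/(dL)^2$, and all $d>D$ together contribute $O(Q^2/D)$. Let $Q\to\infty$ and then $D\to\infty$.
\end{proof}

\section{Smoothing of the moments}\label{smooth}

Let $N\sim\alpha Q^2$, and let $z$, $W$, $f$ be as in the introduction. For large $Q$ the weight $f(n/Q^2)$ vanishes outside $1\leqslant n\leqslant N$. Put
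$$
\Gamma=\Phi\operatorname{diag}\big(f(n/Q^2)\big)\Phi^* .
$$
Then $0\leqslant\Gamma\leqslant\Phi\Phi^*$, and for large $Q$
\begin{equation}\label{trG}
\Tr(\Phi\Phi^*-\Gamma)=|\FF_Q|\sum_{n\leqslant N}\big(1-f(n/Q^2)\big)\ll Q^4/z .
\end{equation}

In $\Tr G^\ell=\Tr(P\Phi\Phi^*)^\ell$ we replace each $P$ by $P_W$ and each $\Phi\Phi^*$ by $\Gamma$, one factor at a time. The projections have norm at most $1$, and the other factors have norm at most $N+Q^2$. Since $|\Tr(XY)|\leqslant\|Y\|\Tr X$ for $X\geqslant0$, the bounds \eqref{trP} and \eqref{trG} give
\begin{equation}\label{smoothed}
\MMM_\ell(Q)=\frac{\Tr(P_W\Gamma)^\ell}{NQ^{2\ell}}+O_{\ell,\alpha}(1/z)
\end{equation}
for large $Q$. The implied constant does not depend on $z$ or $f$.

Similarly, increasing $N$ by $H$ adds to $\Phi\Phi^*$ a positive operator of trace at most $HQ^2$. As long as $N+H\ll Q^2$, this changes $Q^{-2\ell-2}\Tr G^\ell$ by $O_\ell(H/Q^2)$. Once the limits are known to exist, it follows that $\alpha M_\ell(\alpha)$ is locally Lipschitz. Thus part (ii) of Theorem \ref{Tmom} follows from part (i).

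\section{Asymptotic formulas for the moments}\label{moments}

Implied constants in this section may depend on $\ell$, $W$ and $f$.

\subsection{Poisson summation}
The entries of $\Gamma$ are
$$
\Gamma(\theta,\theta')=\sum_nf(n/Q^2)e\big(n(\theta-\theta')\big)=Q^2\sum_{j\in\Z}\widehat f\big(Q^2(\theta'-\theta+j)\big).
$$
Extend $\Gamma$ to whole fibres by this formula; this does not alter $\Tr(P_W\Gamma)^\ell$. The block of $\Gamma$ between the fibres over $\xi$ and $\xi'$ is
$$
Q^2\sum_{j\in\Z}g(\xi'-\xi+j)\,\sigma^j,\qquad g(u)=\widehat f(Q^2u/W),
$$
where $\sigma$ is the permutation matrix with entries $\mathbf 1_{h'=h+1}$. Write $\xi_i=c_i/s_i$, $K_i=K((c_i,s_i),s_i/Q)$ and $\xi_{\ell+1}=\xi_1$. Then
$$
\frac{\Tr(P_W\Gamma)^\ell}{Q^{2\ell}}=\sum_{\substack{0\leqslant\xi_1,\dots,\xi_\ell<1\\ s_1,\dots,s_\ell\leqslant Q}}\ \sum_{j_1,\dots,j_\ell\in\Z}\Tr\big(K_1\sigma^{j_1}\cdots K_\ell\sigma^{j_\ell}\big)\prod_{i=1}^\ell g(\xi_{i+1}-\xi_i+j_i).
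$$

Each trace here is at most $W$ in absolute value. The rationals with denominator at most $Q$ are $Q^{-2}$-separated in $\R$, and $\widehat f$ decays rapidly. Summing over such rationals, we therefore have
\begin{equation}\label{decay}
\sup_\xi\sum_{\xi'}|g(\xi'-\xi)|\ll1,\qquad \sum_{\xi\in[0,1)}\ \sum_{\xi'\notin[0,1)}|g(\xi'-\xi)|\ll1 .
\end{equation}
The terms with some $j_i\neq0$ contribute $O(1)$: apply the second bound to the $i$th factor, and the first bound successively around the cycle. For the same reason, at a further cost of $O(1)$, we may let $\xi_2,\dots,\xi_\ell$ run over all rationals with denominator at most $Q$. Hence
\begin{equation}\label{cycle}
\frac{\Tr(P_W\Gamma)^\ell}{Q^{2\ell}}=\sum_{\substack{0\leqslant\xi_1<1\\ s_1\leqslant Q}}\ \sum_{\substack{\xi_2,\dots,\xi_\ell\in\Q\\ s_2,\dots,s_\ell\leqslant Q}}\Tr(K_1\cdots K_\ell)\prod_{i=1}^\ell g(\xi_{i+1}-\xi_i)+O(1).
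\end{equation}

\subsection{Divisor switching}
For a matrix
\begin{equation}\label{gamma}
\gamma=\begin{pmatrix}c'&s'\\ c&s\end{pmatrix}\in\SL_2(\Z)\quad\text{with } s\geqslant1,\qquad\text{put}\qquad x=\frac{s'}Q,\quad y=\frac sQ .
\end{equation}
The map $\bw\mapsto\bw\gamma$ permutes the coprime pairs. So the rationals with denominator at most $Q$ are exactly the numbers
$$
\xi(\bw)=\frac{mc'+kc}{ms'+ks},\qquad \bw=(m,k)\in\VV(x,y),
$$
each occurring once, and
\begin{equation}\label{switch}
ms'+ks=Q\,v(\bw),\qquad \xi(\bw)-\frac cs=\frac{m}{s(ms'+ks)}=\frac{t(\bw)}{Q^2}.
\end{equation}

Each fraction $\xi_1=c/s$ in \eqref{cycle} has a unique completion $\gamma$ with $0\leqslant s'<s$. As $\xi_1$ varies, $(s',s)$ runs once over the coprime pairs with $0\leqslant s'<s\leqslant Q$. The inner sum in \eqref{cycle} becomes
\begin{equation}\label{inner}
\sum_{\bw_2,\dots,\bw_\ell\in\VV(x,y)}\Tr\Big(\prod_{i=1}^\ell K\big(\bw_i\gamma,v(\bw_i)\big)\Big)\prod_{i=1}^\ell\widehat f\Big(\frac{t(\bw_{i+1})-t(\bw_i)}{W}\Big).
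\end{equation}
Two matrices in $\SL_2(\Z/W\Z)$ with the same second column differ by adding a multiple of that column to the first. By (K3), this conjugates all $\ell$ projections by one and the same shift. Thus \eqref{inner} depends only on $(x,y)$ and on $(s',s)$ modulo $W$.

\subsection{Passing to the integral}
For any real $x$ and $y>0$, distinct elements $(m,k)$, $(\tilde m,\tilde k)$ of $\VV(x,y)$ satisfy
$$
\big|t(m,k)-t(\tilde m,\tilde k)\big|=\frac{|m\tilde k-\tilde mk|}{v(m,k)\,v(\tilde m,\tilde k)}\geqslant1 .
$$
Hence the sum of the absolute values of the terms in \eqref{inner} is $O(1)$, uniformly in $(x,y)$ and $\gamma$. For $T\geqslant1$, the terms with some $|t(\bw_i)|>T$ contribute $O(1/T)$. In particular \eqref{Mz} converges absolutely.

Discard those terms, and also the region $y<1/T$. This changes \eqref{cycle} by $O(Q^2/T)$ and \eqref{Mz} by $O(1/T)$. In what remains, every $\bw_i=(m_i,k_i)$ has $|m_i|\leqslant T$ and $|k_i|\leqslant T(T+1)$, so only finitely many tuples occur. For each tuple and each class of $(s',s)$ modulo $W$, the summand is a bounded function of $(x,y)$, continuous off finitely many algebraic curves. It is therefore Riemann integrable, and Lemma \ref{count} applies with $L=W$. Letting $Q\to\infty$ and then $T\to\infty$, we find
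$$
\frac{\Tr(P_W\Gamma)^\ell}{NQ^{2\ell}}\longrightarrow M_{\ell,z}(\alpha).
$$
By \eqref{smoothed}, the upper and lower limits of $\MMM_\ell(Q)$ both equal $M_{\ell,z}(\alpha)+O_{\ell,\alpha}(1/z)$. Since $z$ is arbitrary, Theorem \ref{Tmom} follows.

\section{The largest eigenvalue}\label{edge}

Fix $Q_0$ and $N_0$ as in Theorem \ref{Tedge}(i), put $\Lambda=\lambda_1(Q_0,N_0)/Q_0^2$, and choose $\beta$ with $(N_0-1)/Q_0^2<\beta<\alpha$. Fix also $0<\varepsilon<\Lambda/4$ and an integer $z\geqslant1$. Implied constants may depend on all of these, and on the objects chosen below, but not on $Q$ or $\gamma$.

\subsection{Localizing an eigenvector}

\begin{lemma}\label{profile}
There is a Schwartz function $\bF=(F_h)_{h\bmod W}:\R\to\C^W$ whose Fourier transform has compact support in $(0,\beta/W)$, such that $\int_\R\|\bF\|^2=W$ and
\begin{equation}\label{prof}
\sum_{\substack{(m,k)=1\\ 1\leqslant k\leqslant Q_0}}\big\|K((m,k),k/Q_0)\,\bF(Q_0^2m/k)\big\|^2\geqslant\Lambda .
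\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be the trigonometric polynomial of a unit eigenvector for $\lambda_1(Q_0,N_0)$. In $\ell^2(\FF_{Q_0})$ we have $\|P_WS\|^2\geqslant\|PS\|^2=\Lambda Q_0^2$.

The function $t\mapsto\bS(t/Q_0^2)$ has frequencies $n/(WQ_0^2)$ with $1\leqslant n\leqslant N_0$, and these lie in an interval of length less than $\beta/W$. Choose a Schwartz function $\phi$ with $\|\phi\|_2=1$ and with $\widehat\phi$ supported in a suitably placed short interval. Then, for every real $u$, the function
$$
\bF_u(t)=\phi(t-u)\,\bS(t/Q_0^2)
$$
has Fourier transform compactly supported in $(0,\beta/W)$. It is not identically zero, since both factors are real analytic.

Let $I(u)=\int\|\bF_u\|^2$, and let $\Sigma(u)$ be the sum in \eqref{prof} formed with $\bF_u$. Both $\|\bS(\xi)\|^2$ and the summand in \eqref{blocks} have period $1$. Unfolding gives
$$
\frac1{Q_0^2}\int_0^{Q_0^2}I(u)\,du=\int_0^1\|\bS(\xi)\|^2d\xi=W,\qquad
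\frac1{Q_0^2}\int_0^{Q_0^2}\Sigma(u)\,du=\frac{\|P_WS\|^2}{Q_0^2}\geqslant\Lambda .
$$
Hence $\Sigma(u)\geqslant\Lambda I(u)/W$ for some $u$. A scalar multiple of this $\bF_u$ has the required properties.
\end{proof}

Fix such an $\bF$, and a finite set $\EE$ of pairs $(m,k)$ contributing at least $\Lambda-\varepsilon$ to \eqref{prof}.

\subsection{Copying the eigenvector}
Now let $Q$ be large and $N\sim\alpha Q^2$. For $\gamma$ as in \eqref{gamma}, define
$$
S_\gamma(\theta)=\sum_{h\in\Z}F_h\big(Q^2(W\theta-h-c/s)\big).
$$
This function has period $1$, and its Fourier coefficients are
\begin{equation}\label{coef}
a_\gamma(n)=b_n\,e\Big(-\frac{nc}{Ws}\Big),\qquad b_n=\frac1{WQ^2}\sum_{h\bmod W}\widehat F_h\Big(\frac n{WQ^2}\Big)e\Big(-\frac{nh}W\Big)\ll Q^{-2}.
\end{equation}
They vanish unless $0<n<\beta Q^2$, so $a_\gamma\in\C^N$ for large $Q$. By Parseval's identity and the decay of $\bF$,
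\begin{equation}\label{norm}
\|a_\gamma\|^2=\int_0^1|S_\gamma(\theta)|^2d\theta=\frac{1+o(1)}{WQ^2}\int_\R\|\bF\|^2=\frac{1+o(1)}{Q^2}.
\end{equation}

The effect of the primes $p>z$ is measured by
\begin{equation}\label{rho}
\rho(q)=\prod_{\substack{p^j\| q\\ p>z}}\frac{\varphi^*(p^j)}{\varphi(p^j)}\geqslant1-\sum_{\substack{p\mid q\\ p>z}}\frac1{p-1}.
\end{equation}

\begin{lemma}\label{copy}
Suppose that $\gamma$ is congruent to the identity modulo $W$, that $\bw=(m,k)\in\VV(x,y)$, and that $t(\bw)=O(1)$. Then the restriction of $PS_\gamma$ to the fibre over $\xi(\bw)$ equals
$$
\rho(ms'+ks)\,K\big(\bw,v(\bw)\big)\,\bF\big(t(\bw)\big)+O(1/Q).
$$
\end{lemma}

\begin{proof}
Let $\theta=(\xi(\bw)+h)/W$ be a point of the fibre that lies in $\FF_Q$, and put $q=q(\theta)$. By \eqref{switch} and the decay of $\bF$,
$$
S_\gamma(\theta)=F_h(t(\bw))+O(Q^{-2}).
$$

On the fractions of denominator $q$, the operator $P'$ projects onto the span of those characters that are not induced from modulus $q/p$ for any $p>z$. Its diagonal entries there equal the proportion of such characters, which is $\rho(q)$. By \eqref{den}, $\rho(q)=\rho(ms'+ks)$.

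Suppose that $P'(\theta,\theta')\neq0$ and $\theta'\neq\theta$. Then the denominator of $\theta'-\theta$ divides $q$ and is prime to $W$. So $W(\theta'-\theta)$ is at distance at least $1/Q$ from $\Z$. Since $W\theta\equiv c/s+O(Q^{-2})\pmod1$, it follows that $W\theta'-c/s$ is at distance $\gg1/Q$ from $\Z$, and hence $S_\gamma(\theta')\ll Q^{-2}$. There are at most $Q$ such points $\theta'$, and the entries of $P'$ have modulus at most $1$. Therefore
$$
(P'S_\gamma)(\theta)=\rho(ms'+ks)F_h(t(\bw))+O(1/Q).
$$
Finally, $P_W$ acts on this fibre by $K(\bw\gamma,v(\bw))$, which equals $K(\bw,v(\bw))$ by (K1).
\end{proof}

\subsection{Averaging over the copies}
In this subsection and the next, take $z\geqslant4\Lambda/\varepsilon$. At the point $(x,y)=(0,1/Q_0)$ we have $v(m,k)=k/Q_0$ and $t(m,k)=Q_0^2m/k$. Decrease $y$ slightly, and then take $x>0$ much smaller still. Around the resulting point there is a closed disc $\Omega\subset\{0<x<y<1\}$ on which $0<v(m,k)\leqslant k/Q_0$ for all $(m,k)\in\EE$, and for which, by (K2) and the continuity of $\bF$,
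\begin{equation}\label{inf}
\sum_{\bw\in\EE}\ \inf_{(x,y)\in\Omega}\big\|K(\bw,v(\bw))\,\bF(t(\bw))\big\|^2\geqslant\Lambda-2\varepsilon .
\end{equation}

Let $\GG$ be the set of matrices \eqref{gamma} that are congruent to the identity modulo $W$ and satisfy $(x,y)\in\Omega$ and $0\leqslant c<Ws$. Each coprime pair $(s',s)\in Q\Omega$ congruent to $(0,1)$ modulo $W$ is the second column of exactly one element of $\GG$. Indeed, the first column is determined up to multiples of the second, and the condition $W\mid c$ fixes the multiple modulo $W$ and forces $c'\equiv1$. By Lemma \ref{count}, $|\GG|\asymp Q^2$.

Fix $(m,k)\in\EE$. For each fixed prime $p>z$, Lemma \ref{count} with $L=Wp$ shows that the proportion of $\gamma\in\GG$ with $p\mid ms'+ks$ tends to $1/(p+1)$. This proportion is also $O(1/p)$ uniformly in $p$ and $Q$, because there are at most $Q/p$ possible values of $ms'+ks$ and at most $Q$ values of $s'$, and these determine $s$. By \eqref{rho} and dominated convergence,
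$$
\frac1{|\GG|}\sum_{\gamma\in\GG}\rho(ms'+ks)^2\geqslant1-\sum_{p>z}\frac2{p^2-1}-o(1)\geqslant1-\frac2z-o(1).
$$

For large $Q$ the numbers $\xi(\bw)$, $\bw\in\EE$, are distinct modulo $1$, so their fibres are disjoint. Lemma \ref{copy} and \eqref{inf} now give
$$
\frac1{|\GG|}\sum_{\gamma\in\GG}\|PS_\gamma\|^2\geqslant\Big(1-\frac2z\Big)(\Lambda-2\varepsilon)-o(1).
$$
Put $u_\gamma=a_\gamma/\|a_\gamma\|$. By \eqref{norm} and the choice of $z$, for large $Q$ we have
\begin{equation}\label{mean}
\frac1{|\GG|}\sum_{\gamma\in\GG}\langle Gu_\gamma,u_\gamma\rangle\geqslant(\Lambda-3\varepsilon)Q^2 .
\end{equation}

\subsection{Counting large eigenvalues}
For $\gamma\in\GG$ the fraction $c/(Ws)\in[0,1)$ has denominator $s\leqslant Q$, since $W\mid c$. It determines $c$ and $s$, and hence $\gamma$, since $0<s'<s$. These fractions are thus distinct elements of $\FF_Q$. By \eqref{coef}, \eqref{norm} and \eqref{als}, every $a\in\C^N$ satisfies
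\begin{equation}\label{bessel}
\sum_{\gamma\in\GG}|\langle a,u_\gamma\rangle|^2\ll Q^2(N+Q^2)\sum_{n\leqslant N}|a_nb_n|^2\ll\|a\|^2 .
\end{equation}

Let $E$ be the spectral projection of $G$ for the eigenvalues above $(\Lambda-4\varepsilon)Q^2$. Then $G\leqslant(\Lambda-4\varepsilon)Q^2+(N+Q^2)E$, so \eqref{mean} implies
$$
\sum_{\gamma\in\GG}\|Eu_\gamma\|^2\geqslant\frac{\varepsilon Q^2}{N+Q^2}|\GG|\gg Q^2 .
$$
Summing \eqref{bessel} over an orthonormal basis of the range of $E$ shows that the left-hand side is $O(\operatorname{rank}E)$. Hence $\operatorname{rank}E\gg N$. As $\varepsilon$ is arbitrarily small, Theorem \ref{Tedge}(i) follows.

For $Q=1$ the form in \eqref{mls} is $|\sum_{n\leqslant N}a_n|^2$, so $\lambda_1(1,N)=N$. Taking $N=\lceil\alpha\rceil$ in \eqref{defC} gives the lower bound in Theorem \ref{Tedge}(ii).

\subsection{Prime conductors}
To prove Theorem \ref{Tprime}, take $Q_0=1$, $N_0=\lceil\alpha\rceil$ and $z=1$. Then $\Lambda=\lceil\alpha\rceil$, $W=1$ and $K(\cdot,v)=\mathbf 1_{v\leqslant1}$. Lemma \ref{profile} provides a scalar function $F$ and an integer $H\geqslant1$ with
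$$
\sum_{|m|\leqslant H}|F(m)|^2\geqslant\Lambda-\varepsilon .
$$

The theorem of Green and Tao \cite{GT} states, in its finite form, that for fixed $k$ and $\delta>0$ and all large $Q$, every set of at least $\delta Q/\log Q$ primes up to $Q$ contains a $k$-term arithmetic progression. By the prime number theorem, for fixed $\delta>0$ and large $Q$ there are therefore integers $s$ and $s'\geqslant1$ such that all the numbers $s+ms'$ with $|m|\leqslant H$ are primes in $[(1-\delta)Q,Q]$. The pair $(s',s)$ is coprime. Complete it to a matrix $\gamma$.

We have $1-\delta\leqslant v(m,1)\leqslant1$ and $t(m,1)=m+O(H\delta)$ for $|m|\leqslant H$, and also $\rho(s+ms')=1+O(1/Q)$. If $\delta$ is small enough, Lemma \ref{copy} shows that the denominators $s+ms'$ alone contribute at least $\Lambda-2\varepsilon-o(1)$ to $\|PS_\gamma\|^2$. This contribution is the part of the left-hand side of \eqref{mls}, evaluated at $a_\gamma$, that comes from these prime moduli. For them $q/\varphi(q)=1+O(1/Q)$. Dividing by \eqref{norm} and letting $\varepsilon\to0$ proves Theorem \ref{Tprime}.

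\section{Appendix: The upper bound for $C(\alpha)$}

It is known that Selberg's majorant of an interval is not extremal when the length of the interval is not an integer; see \cite{Li}. Here is a quantitative form of this fact. Beurling's function
$$
B(x)=\Big(\frac{\sin\pi x}\pi\Big)^2\Big(\frac2x+\sum_{n\geqslant0}\frac1{(x-n)^2}-\sum_{n\geqslant1}\frac1{(x+n)^2}\Big)
$$
gives Selberg's function $b(x)=\frac12\big(B(x)+B(\alpha-x)\big)$. It is integrable, $\widehat b(0)=\alpha+1$, and $\widehat b(t)=0$ for $|t|\geqslant1$; see \cite{Va}. For $x>0$,
\begin{align*}
B(x)-1&=2\Big(\frac{\sin\pi x}\pi\Big)^2\Big(\frac1x-\sum_{n\geqslant1}\frac1{(x+n)^2}\Big),\\
B(-x)+1&=2\Big(\frac{\sin\pi x}\pi\Big)^2\Big(\sum_{n\geqslant0}\frac1{(x+n)^2}-\frac1x\Big).
\end{align*}
By convexity, the last factors are at least $1/(2x^2+x)$ and $1/(2x^2)$ respectively. Thus, for $x\neq0,\alpha$,
$$
b(x)-\mathbf 1_{[0,\alpha]}(x)\gg\frac{\sin^2\pi x}{1+x^2}+\frac{\sin^2\pi(\alpha-x)}{1+(\alpha-x)^2}\gg\frac{\sin^2\pi\alpha}{(1+\alpha)^2(1+x^2)},
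$$
with absolute implied constants. The outer inequality extends to $x=0,\alpha$ by continuity from inside the interval. Put $\delta=c_0(1+\alpha)^{-2}\sin^2\pi\alpha$. If $c_0$ is small enough, then
$$
b_1(x)=b(x)-\delta\Big(\frac{\sin\pi x}{\pi x}\Big)^2
$$
still majorizes $\mathbf 1_{[0,\alpha]}$. Moreover $\widehat b_1(0)=\alpha+1-\delta$, and $\widehat b_1(t)=0$ for $|t|\geqslant1$.

Let $N-1<\alpha Q^2$ and $U\in\ell^2(\FF_Q)$. Since $\FF_Q$ is $Q^{-2}$-separated, Poisson summation gives
$$
\|\Phi^*U\|^2\leqslant\sum_{n\in\Z}b_1\Big(\frac{n-1}{Q^2}\Big)\Big|\sum_{\theta\in\FF_Q}U(\theta)e(-n\theta)\Big|^2=(\alpha+1-\delta)Q^2\|U\|^2 .
$$
As $\lambda_1\leqslant\|\Phi\|^2$, this completes the proof of Theorem \ref{Tedge}(ii).

\begin{thebibliography}{99}

\bibitem{BCLZ} S. Baier, C. C. Corrigan, S. B. Lynch and L. Zhao, \emph{Lower and upper bounds for the large sieve with polynomial moduli}, arXiv:2611.38704.

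\bibitem{BR} F. P. Boca and M. Radziwi\l\l, \emph{Limiting distribution of eigenvalues in the large sieve matrix}, J. Eur. Math. Soc. 22 (2020), 2287--2329.

\bibitem{BZ} F. P. Boca and A. Zaharescu, \emph{The correlations of Farey fractions}, J. London Math. Soc. (2) 72 (2005), 25--39.

\bibitem{BD1} E. Bombieri and H. Davenport, \emph{On the large sieve method}, in Number Theory and Analysis (Papers in Honor of Edmund Landau), Plenum, New York, 1969, 9--22.

\bibitem{BD2} E. Bombieri and H. Davenport, \emph{Some inequalities involving trigonometrical polynomials}, Ann. Scuola Norm. Sup. Pisa (3) 23 (1969), 223--241.

\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{Asymptotic large sieve}, arXiv:1105.1176.

\bibitem{dF} A. de Faveri, \emph{Optimal large sieve for fixed order characters}, arXiv:2610.04045.

\bibitem{Ga} P. X. Gallagher, \emph{The large sieve}, Mathematika 14 (1967), 14--20.

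\bibitem{GT} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. (2) 167 (2008), 481--547.

\bibitem{Li} F. Littmann, \emph{Quadrature and extremal bandlimited functions}, SIAM J. Math. Anal. 45 (2013), 732--747.

\bibitem{Mo} H. L. Montgomery, \emph{The analytic principle of the large sieve}, Bull. Amer. Math. Soc. 84 (1978), 547--567.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{The large sieve}, Mathematika 20 (1973), 119--134.

\bibitem{Ra} O. Ramar\'e, \emph{Eigenvalues in the large sieve inequality}, Funct. Approx. Comment. Math. 37 (2007), 399--427.

\bibitem{Va} J. D. Vaaler, \emph{Some extremal functions in Fourier analysis}, Bull. Amer. Math. Soc. (N.S.) 12 (1985), 183--216.

\end{thebibliography}

\end{document}
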